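\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dist}{\mathsf d}
\newcommand{\dft}{\mathfrak d}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\tr}{tr}

\title{Stratified RCD spaces and Menger compacta are Ricci limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact $n$-dimensional stratified space with an iterated edge metric satisfies a finite-dimensional $\RCD$ condition with lower bound $K$ if and only if it is a limit of closed $(n+2)$-manifolds with Ricci curvature at least $K-o(1)$. There is no restriction on the depth of the stratification or on the topology of the links. We cut out the strata with Schwarzschild metrics and remove the errors by a time change. The same method gives Ricci limit spaces of essential dimension $n$ and covering dimension $m$ for all $2\le m\le n$, among them the universal Menger compacta of dimension at least two.
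\end{abstract}

\maketitle

\section{Introduction}

A Ricci limit space is a measured Gromov--Hausdorff limit of Riemannian manifolds of a fixed dimension, with renormalised volumes, whose Ricci curvatures have a common lower bound. It satisfies the synthetic condition $\RCD(K,N)$ for some $K$ and some finite $N$. In \cite{CMT}, Carron, Mondello and Tewodrose showed that a Kato type bound on the Ricci curvature can be traded for a weight: a bounded time change $(g,\nu_g)\mapsto(e^{2h}g,e^{2h}\nu_g)$ turns a manifold with such a bound into a smooth $\RCD(K,N)$ space. This leaves the problem of knowing which singular spaces can be reached from the smooth ones. We use the time change to construct approximations, and obtain two results on this problem.

The first concerns the question whether every $\RCD(K,N)$ space is a Ricci limit space. The answer is negative if collapsing is forbidden. As observed by De Philippis, Mondino and Topping, the spherical suspension of $\R P^2$ is not a limit of three-manifolds with Ricci curvature bounded below, since non-collapsed limits of these are topological manifolds \cite{ST}. Bertrand, Ketterer, Mondello and Richard \cite{BKMR} placed this example in a large family: a stratified space of dimension $n$ is $\RCD(K,n)$ exactly when $\Ric\ge K$ on its regular part and its cone angles in codimension two are at most $2\pi$. A link of such a space may be singular itself, or be a manifold that does not bound, so in general no smoothing exists. We show that two collapsed dimensions always suffice. Iterated edge spaces are defined in Section \ref{sec:edge}.

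\begin{thm}\label{thA}
Let $X$ be a compact iterated edge space of dimension $n\ge2$, with its Riemannian distance and volume, and let $K\in\R$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\Ric\ge K$ on $X^\reg$, and the cone angles along the strata of codimension two are at most $2\pi$.
\item $X$ is an $\RCD(K,N)$ space for some finite $N$.
\item $X$ is the measured Gromov--Hausdorff limit of a sequence of closed Riemannian $(n+2)$-manifolds $M_i$ with $\Ric\ge K-1/i$.
\end{enumerate}
\end{thm}

The new implication is (i)$\Rightarrow$(iii). When $K\neq0$, a rescaling gives $\Ric\ge K$ in (iii). Some kinds of singularities were already known to be reachable. An orbifold is a limit of its frame bundle, three-dimensional polyhedral manifolds were smoothed in \cite{LMPS}, and the tip of a cone over a smooth manifold can be treated with the doubly warped products of Sha--Yang \cite{SY} and Anderson \cite{An}. We know of no earlier result for general strata with singular links. The question for arbitrary $\RCD(K,N)$ spaces is not settled here, and we do not know whether $n+2$ can be replaced by $n+1$.

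The second result concerns the dimension of limit spaces. An $\RCD(K,N)$ space has an essential dimension $n$: its tangent cone is $\R^n$ at almost every point, and it is $n$-rectifiable as a metric measure space \cite{CN,BS}. This is the main structural conclusion that \cite{CMT} transfers to limits under a Kato bound. Pan and Wei \cite{PW} showed that the Hausdorff dimension of a Ricci limit space can exceed $n$. Hupp, Naber and Wang \cite{HNW} for $n=4$, and then Zhou \cite{Zh} for $n\ge3$, constructed limits in which no open set is a manifold; see \cite{BD} for $n=2$. We show that the covering dimension can be as low as two, whatever $n$ is.

\begin{thm}\label{thB}
Let $(M^n,g)$ be a closed connected manifold with $\Ric\ge K$. Let $2\le m\le n-1$ and $\eps>0$. There are a compact set $X\subset M$, a distance $\dist$ inducing its topology with $\dist_g\le\dist\le\dist_g+\eps$, and a measure $\mu$ on $X$ with $|\mu-\nu_g|(M)\le\eps$, such that:
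\begin{enumerate}[(i)]
\item $(X,\dist,\mu)$ is a limit of closed $(n+2)$-manifolds with $\Ric\ge K-\eps$;
\item $X$ has essential dimension $n$ and covering dimension $m$;
\item if $M$ is $(m-1)$-connected and $n\ge 2m+1$, then $X$ is homeomorphic to the $m$-dimensional universal Menger compactum.
\end{enumerate}
\end{thm}

For $m=n-1$ the construction removes a dense family of small balls and is close to that of \cite{Zh}. The bound $m\ge2$ is optimal.

\begin{crl}\label{corC}
Let $n\ge2$ and $m\le n$. A compact Ricci limit space of essential dimension $n$ and covering dimension $m$ exists if and only if $m\ge2$. Moreover, the essential dimension is not a topological invariant: the two-dimensional Menger compactum is homeomorphic to a Ricci limit space of essential dimension $n$ for every $n\ge5$.
\end{crl}

Both theorems come from an excision procedure. Near a stratum of codimension $k\ge3$, the space looks like the product of $\R^{n-k}$ with a cone $dt^2+t^2\kappa$. We replace the cone by the weighted space
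\[
P^{-1}dt^2+t^2\kappa,\qquad\text{with density }\sqrt P,\qquad P=1-t^{2-k},\quad t\ge1.
\]
This is the base of a Riemannian Schwarzschild metric. It has non-negative Bakry--\'Emery curvature, and a totally geodesic boundary in place of the tip. The gluing errors are unbounded, particularly near the singular set of the link, and we do not try to make them pointwise small. We show that they are small as a quadratic form relative to the Dirichlet energy. By Hardy inequalities, this property survives the excision of the remaining strata. A time change then removes all the errors, and a two-sphere fibre converts the weight and the boundary into a closed Riemannian manifold.

Schwarzschild metrics were used by Anderson \cite{An} to excise points from flat tori. The use of a weight to pay for a surgery appears in \cite{HNW,RT}. Absorbing negative curvature by a time change is the idea of \cite{CMT}, built on \cite{HS}. Versions with boundary or singular terms are in \cite{St,BT,BRRT}. We need a variant in which the conformal factor is not uniformly bounded.

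Section \ref{sec:time} contains this variant. Section \ref{sec:edge} collects the estimates on iterated edge spaces. We prove Theorem \ref{thA} in Section \ref{sec:A}, and Theorem \ref{thB} and its corollary in Section \ref{sec:B}.

\section{The Bakry--\'Emery condition under a small defect}\label{sec:time}

A weighted manifold is a triple $(W^n,g,\mu)$ with $\mu=e^{-f}\nu_g$ and $f$ smooth. It may have a boundary and corners. We write $L$ for its non-negative weighted Laplacian and set, for $N>n$,
\[
\Ric_N=\Ric+\nabla df-\frac{df\otimes df}{N-n}.
\]
On the boundary, $\mathbf n$ is the outward unit normal, $\II=\nabla\mathbf n$, and $\mu_\partial$ is $e^{-f}$ times the area measure. An empty boundary counts as strictly convex. If $W$ is compact and connected, with smooth convex boundary and $\Ric_N\ge K$, then it is an $\RCD(K,N)$ space \cite{Han}.

\subsection{Transformation rule}

The next lemma is a weighted form of the computation in \cite[Section 2]{CMT}.

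\begin{lemm}\label{lem:TC}
Let $n<N<N'$. The following holds for all $\lambda$ larger than a constant $\lambda(n,N,N')\ge2$. If $\varphi>0$ is smooth and $h=\lambda^{-1}\log\varphi$, then $(W,e^{2h}g,e^{2h}\mu)$ satisfies
\[
\overline{\Ric}_{N'}\ge\Ric_N+\frac{L\varphi}{\lambda\varphi}\,g,\qquad
\overline{\II}=e^h\Big(\II+\frac{\partial_{\mathbf n}\varphi}{\lambda\varphi}\,g\Big).
\]
\end{lemm}

\begin{proof}
The second formula is the usual conformal rule. The new weight is $\bar f=f+(n-2)h$, and the conformal rules for the Ricci tensor and the Hessian give
\[
\overline{\Ric}+\overline\nabla d\bar f=\Ric+\nabla df+(Lh)g-(n-2)\,dh\otimes dh-df\otimes dh-dh\otimes df.
\]
Let $v$ be a $g$-unit vector, $a=df(v)$ and $b=dh(v)$. Then
\[
(\overline{\Ric}_{N'}-\Ric_N)(v,v)-Lh=\frac{a^2}{N-n}-\frac{(a+(n-2)b)^2}{N'-n}-2ab-(n-2)b^2.
\]
The coefficient of $a^2$ is positive, so the right-hand side is at least $-\lambda b^2$ for large $\lambda$. Finally $Lh-\lambda|dh|^2=L\varphi/(\lambda\varphi)$.
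\end{proof}

\subsection{The defect}

Fix $K\in\R$ and $N>n$. Let $V$ on $W$ and $B$ on the faces of $\partial W$ be the smallest non-negative functions such that $\Ric_N\ge(K-V)g$ and $\II\ge-Bg$. Set
\[
\cQ(\psi)=\int_WV\psi^2\di\mu+\int_{\partial W}B\psi^2\di\mu_\partial,\qquad
\|\psi\|^2=\int_W(|d\psi|^2+\psi^2)\di\mu .
\]
The \emph{defect} $\dft(W)$ is the supremum of $\cQ(\psi)/\|\psi\|^2$ over smooth compactly supported $\psi\ne0$. These functions need not vanish on $\partial W$.

\begin{lemm}\label{lem:round}
Let $W$ be a compact weighted manifold with corners. There are domains $W^\tau\subset W$ with smooth boundary, which differ from $W$ only within distance $O(\tau)$ of the corners, such that $\limsup_{\tau\to0}\dft(W^\tau)\le\dft(W)$.
\end{lemm}

\begin{proof}
Let $b_j\ge0$ be defining functions of the faces. Take a smooth convex function $\omega\ge0$ with $\omega(0)=1$ and $\omega=0$ on $[1,\infty)$, and let
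\[
W^\tau=\Big\{\sum\nolimits_j\omega(b_j/\tau)\le1\Big\}.
\]
The $b_j$ that vanish at a given point have independent differentials there. So on $\partial W^\tau$ the gradient of the sum has norm at least $c/\tau$. Its Hessian is at least $-C/\tau$, because $\omega$ is convex. Hence $\II\ge-C$ on $\partial W^\tau$, uniformly in $\tau$. The domains $W^\tau$ are uniformly Lipschitz, and $\partial W^\tau\setminus\partial W$ has area $O(\tau)$.

Take functions $\psi_\tau$ of norm one on $W^\tau$, and extend them to a bounded family in $H^1(W)$. Along a subsequence they converge to some $\psi$ with $\|\psi\|\le1$, weakly in $H^1(W)$ and strongly in $L^2(W)$ and $L^2(\partial W)$. Their traces are bounded in $L^p(\partial W^\tau)$ for some $p>2$, so the new part of the boundary contributes $o(1)$. Thus $\limsup\cQ_{W^\tau}(\psi_\tau)\le\cQ_W(\psi)\le\dft(W)$.
\end{proof}

Let $(\Omega,g,\mu)$ be a connected weighted $n$-manifold without boundary, of finite measure, whose metric completion $X$ is compact. We say that compact connected weighted $n$-manifolds $(W_i,g_i,\mu_i)$, with maps $F_i\colon W_i\to X$, \emph{exhaust} $\Omega$ if:
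\begin{itemize}
\item $F_i$ is $(1+o(1))$-Lipschitz and $\mu_i(W_i)\to\mu(\Omega)$;
\item each open set $U\Subset\Omega$ is, for large $i$, an open subset of the interior of $W_i$ on which $g_i=g$, $\mu_i=\mu$ and $F_i$ is the identity.
\end{itemize}

\begin{prop}\label{prop:absorb}
Assume that $\Ric_N\ge K$ on $\Omega$, that the $W_i$ have smooth boundary and exhaust $\Omega$, and that $\dft(W_i)\to0$. Let $N'>N$. For large $i$ there are smooth functions $h_i\ge0$ such that $(W_i,e^{2h_i}g_i,e^{2h_i}\mu_i)$ has strictly convex boundary and $\Ric_{N'}\ge K-o(1)$. For these structures, the $F_i$ are $o(1)$-isometries and the push-forward measures converge to $\mu$ in total variation.
\end{prop}

\begin{proof}
Choose $N<N_1<N'$, and a $\lambda$ for which Lemma \ref{lem:TC} applies to $(N,N_1)$ and to $(N_1,N')$. We omit the index $i$ on functions.

\emph{Step 1: a uniform lower bound.} Replace $V$ and $B$ by strictly larger smooth functions, so close to them that $\cQ\le\eps_i\|\cdot\|^2$ still holds with $\eps_i\to0$. The Lax--Milgram theorem gives $\xi\in H^1(W_i)$ such that
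\[
\langle\xi,\psi\rangle_{H^1}-\lambda\cQ(\xi,\psi)=\lambda\cQ(1,\psi)\qquad\text{for all }\psi\in H^1(W_i).
\]
Taking $\psi=\min(\xi,0)$ shows that $\xi\ge0$. Taking $\psi=\xi$ shows that $\|\xi\|\le2\lambda\eps_i\|1\|\to0$. The function $\varphi=1+\xi$ is smooth up to the boundary and solves
\[
L\varphi=\lambda V\varphi+1-\varphi,\qquad\partial_{\mathbf n}\varphi=\lambda B\varphi .
\]
Let $(\bar g_i,\bar\mu_i)$ be the time change by $h=\lambda^{-1}\log\varphi\ge0$. By Lemma \ref{lem:TC}, the boundary is strictly convex and
\begin{equation}\label{eq:first}
\overline{\Ric}_{N_1}\ge\Big(K-\frac{1-\varphi^{-1}}{\lambda}\Big)e^{-2h}\,\bar g_i\ge-(|K|+1)\,\bar g_i .
\end{equation}
The original $V$ vanishes on any given compact subset of $\Omega$ for large $i$. Interior elliptic estimates therefore give $\varphi\to1$ locally uniformly on $\Omega$. Since $1\le e^{2h}\le\varphi$, we also have $\bar\mu_i(W_i)\to\mu(\Omega)$. This proves the convergence of the measures.

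\emph{Step 2: convergence of the distances.} Let $E\subset\Omega$ be compact. Curves in $\Omega$ give $\bar\dist_i\le\dist+o(1)$ uniformly on $E\times E$. The reverse inequality follows from $\bar g_i\ge g_i$ and the Lipschitz bound on $F_i$. Fix $\tau\in(0,1)$ and suppose that $\mu(E)\ge\mu(\Omega)/2$. If $E$ is not $\tau$-dense in $W_i$, some point lies at distance exactly $\tau$ from $E$. By \eqref{eq:first} and the Bishop--Gromov inequality, the open $\tau$-ball around this point has measure at least $c(\tau)>0$ for large $i$, where $c(\tau)$ does not depend on $E$. This is impossible when $\mu(\Omega\setminus E)<c(\tau)$. Hence the $F_i$ are $o(1)$-isometries.

\emph{Step 3: the sharp lower bound.} By \eqref{eq:first}, we have $\overline{\Ric}_{N_1}\ge K-V'$ for smooth functions $V'\ge0$ that are uniformly bounded and satisfy $\int V'\di\bar\mu_i\to0$. Our spaces are $\RCD(-|K|-1,N_1)$, with bounded diameters and with masses bounded below. So their Neumann heat kernels at time $\tau$ are bounded by a constant $C(\tau)$ \cite{JLZ}. The Neumann solution $\zeta=(\bar L+1)^{-1}V'$ then satisfies
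\[
0\le\zeta=\int_0^\infty e^{-t}e^{-t\bar L}V'\di t\le\tau\sup V'+C(\tau)\int V'\di\bar\mu_i
\]
for all $\tau>0$. Thus $\zeta\to0$ uniformly. For $\varphi'=1+2\lambda\zeta$ and large $i$, we get $\bar L\varphi'/(\lambda\varphi')\ge V'-2\zeta$. The time change associated with $\varphi'$ is uniformly small, keeps the boundary strictly convex, and gives $\Ric_{N'}\ge K-o(1)$.
\end{proof}

\subsection{Removing the weight and the boundary}

We use Perelman's gluing lemma \cite{Pe} in the form proved in \cite{Sc}. If two compact manifolds with $\Ric\ge K$ are glued along isometric boundaries, and the sum of the second fundamental forms is positive definite, then the glued metric is a uniform limit of smooth metrics with $\Ric\ge K-o(1)$. For closed $W$, the next statement is due to Lott \cite{Lo}.

\begin{prop}\label{prop:close}
A compact connected weighted manifold $(W^n,g,\mu)$ with smooth strictly convex boundary and $\Ric_{n+2}\ge K$ is a measured Gromov--Hausdorff limit of closed $(n+2)$-manifolds with $\Ric\ge K-o(1)$.
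\end{prop}

\begin{proof}
Write $\mu=v^2\nu_g$ and give $W\times\mathbb S^2$ the metric $g+\eps^2v^2g_{\mathbb S^2}$. Its Ricci tensor has no mixed terms. It equals $\Ric_{n+2}$ in the directions of $W$ and $(\eps v)^{-2}+O(1)$ in the unit directions of the sphere. The second fundamental form of the boundary is at least $c>0$ along $\Sigma=\partial W$ and is $O(1)$ along the sphere.

Let $(D,g_D)$ be the ball of radius $s_0=\pi\eps/3$ in the round three-sphere of radius $2\eps$. Its boundary is a round sphere of radius $\eps$. Let $s$ be the distance to the centre, let $a=\exp(A(s_0^2-s^2))$ for a constant $A$, and give $\Sigma\times D$ the metric $a^2g_\Sigma+v^2g_D$. The diagonal blocks of its Ricci tensor are
\begin{gather*}
\Ric_\Sigma-3\frac{\nabla dv}{v}-\frac{a\tr\nabla da+(n-2)|da|^2}{v^2}\,g_\Sigma,\\
\Ric_D-(n-1)\frac{\nabla da}{a}-\frac{v\tr\nabla dv+2|dv|^2}{a^2}\,g_D,
\end{gather*}
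and the mixed block is $n\,d\log v\otimes d\log a=O(A\eps)$. We have $-\tr\nabla da\ge A$ for small $\eps$, and $\Ric_D=g_D/(2\eps^2)$. So $\Ric\ge K$ if $A$ is large and then $\eps$ is small. The second fundamental form of the boundary is $O(A\eps)$ along $\Sigma$ and at least $c/\eps$ along the sphere.

The gluing lemma therefore applies to $W\times\mathbb S^2$ and $\Sigma\times D$. As $\eps\to0$, the projection of their union to $W$ is an $o(1)$-isometry. It pushes the volume forward to $4\pi\eps^2\mu$ plus a measure of mass $O(\eps^3)$.
\end{proof}

\section{Iterated edge spaces}\label{sec:edge}

\subsection{Definitions}

We refer to \cite{ALMP} for smoothly stratified spaces. Such a compact space $X$ is the union of a dense $n$-manifold $X^\reg$ and of finitely many singular strata $S$, which we take to have codimension at least two. Each $S$ has a tube, with a projection $\pi_S$ and a radial function $r_S$, which is a bundle of cones over a compact stratified link. We assume that $X$ and the links have connected regular parts.

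Polar coordinates along the strata give a compact manifold with corners $\tilde X$. Its interior is $X^\reg$, and it has one boundary hypersurface $H_S$ for each stratum. Suppose that $p\in\tilde X$ lies on exactly $H_{S_1},\dots,H_{S_\ell}$, where the codimensions are $k_1>\dots>k_\ell$. Then $p$ lies over $S_1$, and it has a neighbourhood which is an \emph{adapted box}. This is a box with coordinates
\[
(y_1,x_1,y_2,x_2,\dots,y_\ell,x_\ell,z),\qquad 0\le x_j<1,
\]
where $y_j$ and $z$ are groups of variables, such that:
\begin{itemize}
\item $H_{S_j}=\{x_j=0\}$, and there are $k_j$ coordinates from $x_j$ onwards;
\item where $x_1\cdots x_{j-1}>0$, the map $\pi_{S_j}$ is the projection to $(y_1,x_1,\dots,y_j)$, and $r_{S_j}/x_j$ is a smooth positive function of these variables;
\item $r_{S_1}=x_1$.
\end{itemize}
In an adapted box we write
\[
r=x_1,\qquad\sigma=x_1\cdots x_\ell,\qquad
\rho=\begin{cases}x_\ell&\text{if }k_\ell=2,\\1&\text{if }k_\ell\ge3.\end{cases}
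\]
Let $(e_a)$ be the frame dual to $dy_1,\ dx_1,\ x_1dy_2,\ x_1dx_2,\ \dots,\ \sigma\,dz$. The fields $E_a=\sigma e_a$ and the functions $E_a\log x_j$ are smooth up to the boundary, and the brackets $[E_a,E_b]$ are smooth combinations of the $E_c$.

\begin{defi}\label{def:edge}
A smooth metric $g$ on $X^\reg$ is an \emph{iterated edge metric} if, for some $\alpha\in(0,1)$, the following hold in each adapted box.
\begin{enumerate}
\item[(E1)] The matrix $g(e_a,e_b)$ and its derivatives of order at most two along the $E_c$ extend to $\alpha$-H\"older functions on the box. The extended matrix is positive definite.
\item[(E2)] On $\{r=0\}$, this matrix is that of $g_{S_1}+dr^2+r^2\kappa_{y_1}$. Here $g_{S_1}$ is a smooth metric on $S_1$, and $\kappa_{y_1}$ is a smooth family of metrics on the regular part of the link.
\end{enumerate}
The metric completion of $X^\reg$ is then $X$, which we call an \emph{iterated edge space}. In codimension two, the length of the link is the cone angle.
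\end{defi}

These are the usual asymptotics of iterated edge metrics, with two scale-invariant derivatives controlled as well. The link metrics may vary along the strata. Products, spherical suspensions and spherical joins, iterated any number of times starting from closed connected Riemannian manifolds, give examples.

At a point $(y^0,0,w^0)$ in the interior of $H_{S_1}$, consider the \emph{dilations}
\[
(y,t,w)\mapsto(y^0+\delta y,\delta t,w),\qquad w=(y_2,\dots,z).
\]
In the new variables the fields $E_a$ do not depend on $\delta$. By (E2), the metrics $\delta^{-2}g$ converge locally uniformly to $|dy|^2+dt^2+t^2\kappa_{y^0}$ as $\delta\to0$. By (E1), their derivatives of order at most two converge too, so the convergence holds in $C^2_{\mathrm{loc}}$. Consequently, condition (i) of Theorem \ref{thA} implies that
\begin{equation}\label{eq:link}\tag{L}
\Ric_\kappa\ge(k-2)\kappa\ \text{ in codimension }k\ge3,\qquad\text{and the cone angles are at most }2\pi.
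\end{equation}

We shall cut out the strata one at a time. The intermediate spaces have the following form.

\begin{defi}\label{def:adm}
A triple $(W,g,f)$ is \emph{admissible} if:
\begin{itemize}
\item $W\subset X$ is a compact set defined by finitely many inequalities $b_j\ge0$. The $b_j$ are smooth on $X^\reg$, and near $S\cap W$ they are pull-backs by $\pi_S$ of smooth functions. Those that vanish at a point of $W$ have independent differentials along the stratum, regular or singular, of that point.
\item Over $W$, the metric $g$ satisfies (E1), (E2) and \eqref{eq:link}.
\item Over $W$, the function $f$ is smooth on $\tilde X$ and constant on the fibres of each $H_S\to S$. Near a stratum of codimension two, it factors through $\pi_S$.
\end{itemize}
Its defect is that of the weighted manifold with corners $(W\cap X^\reg,g,e^{-f}\nu_g)$.
\end{defi}

Only the stratification near $W$ matters in this definition. Around a point over $W$, we can take the vanishing $b_j$ as some of the coordinates $y_1$. We always do so. The part $Q$ of a small closed adapted box that lies over $W$ is then again a box.

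\subsection{Hardy inequalities}

\begin{lemm}\label{lem:hardy}
Let $Q$ be such a box for an admissible triple, and let $\beta\in(0,1]$. There is a constant $C$ such that, for all small $a\ge0$ and all smooth $\psi$ on $Q_a=Q\cap\{r\ge a\}$ vanishing near $\{\sigma=0\}$,
\[
\int_{Q_a}\frac{\rho^\beta}{\sigma^2}\psi^2\di\mu+\int_\Gamma\frac{\rho^\beta}{\sigma}\psi^2\di\mu_\partial\le C\int_{Q_a}(|d\psi|^2+\psi^2)\di\mu .
\]
Here $\Gamma$ is either $\{r=a\}$ or a side of $Q_a$ on which one of the coordinates $y_1$ is constant. If $k_1\ge3$, the right-hand side also bounds $\int_{Q_a}r^{-2}\psi^2\di\mu$.
\end{lemm}

\begin{proof}
Let $\gamma>0$ and $0\le a\le s/2$. An integration by parts, in which the boundary term at $a$ has a favourable sign, gives
\[
\int_a^su^2x^{\gamma-1}\di x\le C(\gamma,s)\int_a^s(u'^2+u^2)\,x^{\gamma+1}\di x .
\]
Set $\sigma_j=x_1\cdots x_j$ and $\sigma_0=1$. By (E1), the density of $\mu$ is comparable to $\prod x_j^{k_j-1}$, and $|\partial_{x_j}\psi|\le C\sigma_{j-1}|d\psi|$. If $k_j\ge3$, we apply the inequality in the variable $x_j$ with $\gamma=k_j-2$ and obtain
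\[
\int_{Q_a}\sigma_j^{-2}\psi^2\di\mu\le C\int_{Q_a}(|d\psi|^2+\sigma_{j-1}^{-2}\psi^2)\di\mu .
\]
If $k_\ell=2$, we take $\gamma=\beta$ for $j=\ell$, which inserts the factor $\rho^\beta$ on the left. Induction on $j$ proves the two interior bounds.

For the side $\{r=a\}$, use $\psi(a)^2\le a^{-1}\int_a^{2a}\psi^2\di r+2\int_a^{2a}|\psi\,\partial_r\psi|\di r$. Multiply by $\rho^\beta/\sigma$, integrate in the other variables, and apply the Cauchy--Schwarz inequality and the interior bound. The other sides are treated in the same way, using an interval of fixed length in $y_1$.
\end{proof}

\subsection{Curvature near a stratum}

Let $Q$ be as above. On $Q\cap\{r\ge t_0\delta\}$, where $t_0>0$, consider modifications of the form
\[
g_\delta=A_1(r/\delta)\,g+A_2(r/\delta)\,g',\qquad f_\delta=f+A_3(r/\delta).
\]
The $A_j$ are smooth on $[t_0,\infty)$ and constant for large $t$. The symmetric tensor $g'$ has smooth components on $Q$ in the frame $(e_a)$, and the matrix of $A_1g+A_2g'$ is positive definite. Under the dilations, $(\delta^{-2}g_\delta,f_\delta)$ converges in $C^2_{\mathrm{loc}}$ to a weighted manifold, which we call the \emph{model}.

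\begin{lemm}\label{lem:freeze}
There is a function $\Phi$ on $Q\times[t_0,\infty)$, independent of $\delta$ and uniformly $\alpha$-H\"older in the first variable, such that the lowest eigenvalue of $\Ric_N(g_\delta,f_\delta)$ at $p$ is $\sigma^{-2}\Phi(p,r(p)/\delta)$. For $p$ in the interior of $\{r=0\}$, the value $\Phi(p,t)$ is $(t\,x_2\cdots x_\ell)^2$ times the corresponding eigenvalue of the model.

The same holds, with first powers in place of squares, for the lowest principal curvature of the level sets of $r$ or of one of the coordinates $y_1$.
\end{lemm}

\begin{proof}
By the Koszul formula, the components of $\sigma^2\Ric_N$ and $\sigma\II$ in the frame $(e_a)$ are smooth functions of the point of $Q$, of the matrix of $g_\delta$, and of the derivatives of order at most two of this matrix and of $f_\delta$ along the $E_c$. Moreover $E_c(A_j(r/\delta))=(E_c\log r)\,tA_j'(t)$ with $t=r/\delta$. So these components depend on $\delta$ only through $t$. They are H\"older in $p$ by (E1), and so are the lowest eigenvalues. To find the values on $\{r=0\}$, let $\delta\to0$ with $t$ fixed.
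\end{proof}

\section{Proof of Theorem \ref{thA}}\label{sec:A}

We fix $K\in\R$ and $N\ge n+1$. We also fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and we set $\beta=\alpha/2$.

\subsection{Excision of a stratum of codimension at least three}

Let $(W,g,f)$ be admissible. Let $S$ have the largest codimension $k$ among the strata that meet $W$, and assume that $k\ge3$. Then $S\cap W$ is compact. We work in a fixed small neighbourhood of it and write $r=r_S$. For $1<t_0\le2$, $R\ge3$ and small $\delta$, set
\begin{gather*}
P(t)=1-\chi(t/R)\,t^{2-k},\qquad W_\delta=W\setminus\{r<t_0\delta\},\\
g_\delta=g+\big(P(r/\delta)^{-1}-1\big)dr^2,\qquad f_\delta=f-\tfrac12\log P(r/\delta).
\end{gather*}
We have $g_\delta\ge g$, and nothing changes outside $\{r\le2R\delta\}$.

\begin{prop}\label{prop:excise}
For each $\eps>0$ there are $t_0$ and $R$ such that, for all small $\delta$, the triple $(W_\delta,g_\delta,f_\delta)$ is admissible and
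\[
\dft(W_\delta)\le\dft(W)+\eps .
\]
Its total measure tends to that of $W$ as $\delta\to0$.
\end{prop}

\begin{proof}
Near any other stratum $S'$, the function $r$ factors through $\pi_{S'}$. So the modification changes $g_{S'}$ and leaves the link metrics unchanged. The new face is a level set of $x_1$, while the old faces are level sets of coordinates $y_1$. This proves admissibility.

Cover the part of $\tilde X$ over $S\cap W$ by finitely many boxes $Q$. Below, $C$ does not depend on $t_0$, $R$ or $\delta$, while $C'$ may depend on $t_0$ and $R$. Quantities computed for the new triple carry the index $\delta$. Comparing $g$ with the metric for which $(e_a)$ is orthonormal, we get
\begin{equation}\label{eq:compare}
C^{-1}\mu\le\mu_\delta\le C\mu,\qquad P\,(\partial_r\psi)^2\le C|d\psi|^2_{g_\delta},\qquad g_\delta\le C'g .
\end{equation}
Moreover $g_\delta\le Cg$ on $\{r\ge2\delta\}$. The claim on the total measure follows.

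\emph{Step 1: the model.} The model is $|dy|^2+P^{-1}dt^2+t^2\kappa$, with density a constant multiple of $\sqrt P$. Its tensor $\Ric_{n+1}$ is block diagonal and vanishes in the directions $y$. Its value on the unit radial vector and its restriction to the link are
\[
-\frac{P''}{2}-\frac{(k-1)P'}{2t}\qquad\text{and}\qquad\Ric_\kappa-\big((k-2)P+tP'\big)\kappa .
\]
For $P=1-t^{2-k}$ and for $P=1$, these equal $0$ and $\Ric_\kappa-(k-2)\kappa$. Hence \eqref{eq:link} gives
\[
\Ric_N\ge\Ric_{n+1}\ge-CR^{-1}t^{-2}\,\mathbf 1_{[R,2R]}(t).
\]
The level sets of the coordinates $y$ are totally geodesic. The principal curvatures of the boundary $\{t=t_0\}$ are $0$ and $-\sqrt{P(t_0)}/t_0$.

\emph{Step 2: pointwise bounds.} Let $\Phi$ be given by Lemma \ref{lem:freeze}. We claim that $\Phi(p,t)=0$ when $\rho(p)=0$. By continuity, we may assume that $p$ is in the interior of the face $\{x_\ell=0\}$. Fix $\delta=r(p)/t$. The metric $g_\delta$ is an iterated edge metric near $p$, so the dilations at $p$ converge to the product of $\R^{n-2}$ with a flat cone, with constant weight. This proves the claim. In that limit, the level sets of $r$ and of the coordinates $y_1$ are products of a hyperplane with the cone. So the function attached to their principal curvatures vanishes at $(p,t)$ too.

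Let $p_0$ be obtained from $p\in Q$ by setting $r=0$. The claim and the H\"older bound give
\[
|\Phi(p,t)-\Phi(p_0,t)|\le C'\min(r,\rho)^\alpha\le C'(r\rho)^\beta,
\]
and similarly for the principal curvatures. With Step 1 and $\sigma\le r\rho$, we obtain
\begin{align*}
V_\delta&\le CR^{-1}r^{-2}\mathbf 1_{\{r\ge R\delta\}}+C'(r\rho)^\beta\sigma^{-2},\\
B_\delta&\le C'(r\rho)^\beta\sigma^{-1}&&\text{on the old faces},\\
B_\delta&\le\sqrt{P(t_0)}\,\delta^{-1}+C'(r\rho)^\beta\sigma^{-1}&&\text{on the new face}.
\end{align*}

\emph{Step 3: the region $r\le\sqrt\delta$.} Let $\psi$ be a test function on $W_\delta\cap X^\reg$. By Lemma \ref{lem:hardy} with $a=t_0\delta$ and by \eqref{eq:compare}, the terms containing $C'$ contribute at most $C'\delta^{\beta/2}\|\psi\|_\delta^2$ to $\cQ_\delta(\psi)$ in this region. By the same lemma with $a=2\delta$, the term containing $R^{-1}$ contributes at most $CR^{-1}\|\psi\|_\delta^2$.

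To bound the remaining term, set $\Lambda=\int_{t_0}^3P^{-1}\di t\ge1$. On each radial line, compare $\psi(t_0\delta)$ with $\psi(r)$ by the Cauchy--Schwarz inequality, and average over $r\in[2\delta,3\delta]$. This gives
\[
\frac{\psi(t_0\delta)^2}{\delta}\le\frac{2}{\delta^2}\int_{2\delta}^{3\delta}\psi^2\di r+2\Lambda\int_{t_0\delta}^{3\delta}P\,(\partial_r\psi)^2\di r .
\]
The boundary measure of the new face is $\sqrt{P(t_0)}$ times the one induced by $(g,f)$. We integrate in the other variables and use \eqref{eq:compare} and Lemma \ref{lem:hardy}. The remaining term contributes at most $CP(t_0)\Lambda\|\psi\|^2_\delta$.

\emph{Step 4: the rest of $W_\delta$.} Assume that $2R\delta<\delta^{3/4}$. Let $\eta$ be a cut-off function that vanishes on $\{r\le\delta^{3/4}\}$, equals one outside $\{r<\sqrt\delta\}$, and satisfies $|d\eta|\le C/(r|\log\delta|)$. The old and new structures agree on its support. By Lemma \ref{lem:hardy}, the contribution of the region where $\eta=1$ is at most
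\[
\cQ(\eta\psi)\le\dft(W)\|\eta\psi\|^2\le\dft(W)\Big(1+\frac{C}{|\log\delta|}\Big)^2\|\psi\|^2_\delta .
\]
Altogether,
\[
\limsup_{\delta\to0}\dft(W_\delta)\le\dft(W)+CR^{-1}+CP(t_0)\Lambda .
\]
As $t_0\to1$, the product $P(t_0)\Lambda$ is $O((t_0-1)|\log(t_0-1)|)$. It remains to choose $R$ large and $t_0$ close to $1$.
\end{proof}

\subsection{Smoothing in codimension two}

In an adapted box with $k_\ell=2$, the metric of the circle link is $dz^2$ multiplied by the ratio of the last two diagonal entries of the matrix in (E1). Since $\tilde X$ is compact, the cone angles of $X$ are at least $2\pi a_0$ for some $a_0>0$. Excision does not change them.

\begin{prop}\label{prop:two}
Let $(W,g,f)$ be admissible. Assume that all singular strata meeting $W$ have codimension two, with angles at least $2\pi a_0$. Then $W$ has the structure of a smooth manifold with corners, on which $f$ is smooth. It carries smooth metrics $g_\delta$, equal to $g$ outside $\{r\le2\delta\}$, such that
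\[
\limsup_{\delta\to0}\dft(W,g_\delta,f)\le C(n,a_0)\,\dft(W,g,f).
\]
The total measures converge to that of $(W,g,f)$. There are $(1+o(1))$-Lipschitz maps $(W,g_\delta)\to(W,g)$ equal to the identity outside $\{r\le\sqrt\delta\}$.
\end{prop}

\begin{proof}
Let $S$ be the singular set of $W$, and let $2\pi a(y)$ be the angle at $y\in S$. Normalised arclength on the links identifies $H_S$ with the unit circle bundle of a Euclidean plane bundle over $S$. A collar compatible with $\pi_S$ and $r$ identifies the tube with a disc bundle. This defines the smooth structure. The functions $f$ and $b_j$ are smooth, since they factor through $\pi_S$.

Choose a metric connection on the plane bundle. Let $\theta$ be its angular form, defined up to sign, and set
\[
g_0=g_S+dr^2+a^2r^2\theta^2,\qquad g_1=g_S+a^2(dr^2+r^2\theta^2),\qquad g_\delta=g+\chi(r/\delta)(g_1-g).
\]
By (E1) and (E2), we have $|g-g_0|_{g_0}=O(r^\alpha)$. The metric $g_1$ is smooth across $S$. For small $\delta$ we get $\frac12a_0^2\,g\le g_\delta\le2g$, which proves the claim on the measures.

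On $\{r\le\delta\}$ we have $g_\delta=g_1$, so $V_\delta$ and $B_\delta$ are uniformly bounded there. On $\{r\ge\delta\}$, the model has constant weight and metric
\[
|dy|^2+A(t)\,dt^2+a^2t^2dz^2,\qquad A=1-(1-a^2)\chi .
\]
The Gauss curvature of the last factor is $A'/(2tA^2)$, which is non-negative because $a\le1$. The faces are totally geodesic in the model. Lemma \ref{lem:freeze} therefore gives $V_\delta\le Cr^{\alpha-2}$ and $B_\delta\le Cr^{\alpha-1}$ on $\{r\le2\delta\}$. For $\psi$ supported away from $S$, Lemma \ref{lem:hardy} yields
\[
\cQ_\delta(\psi)\le\big(\dft(W,g,f)+C\delta^\beta\big)\|\psi\|^2\le C(n,a_0)\big(\dft(W,g,f)+C\delta^\beta\big)\|\psi\|_\delta^2 .
\]
Such functions are dense in $H^1(W,g_\delta)$, because a submanifold of codimension two has zero capacity. This proves the bound on the defect.

Finally, let $u(r)$ vanish on $[0,2\delta]$, equal $r$ for $r\ge\sqrt\delta$, and be affine in between. Then $u\le r$ and $0\le u'\le1+o(1)$. Since $\pi_S^*g_S\le(1+o(1))g_\delta$ on $\{r\le2\delta\}$, the map that replaces $r$ by $u(r)$ is $(1+o(1))$-Lipschitz.
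\end{proof}

\subsection{Proof of Theorem \ref{thA}}

\begin{proof}
The implication (iii)$\Rightarrow$(ii) is the stability of the $\RCD$ condition. The implication (ii)$\Rightarrow$(i) is standard, see \cite{BKMR}. Indeed, the $\RCD(K,N)$ condition restricts to small convex balls in $X^\reg$ and gives $\Ric\ge K$ there. It also forces the tangent cones to be $\RCD(0,N)$, which excludes angles larger than $2\pi$.

Assume (i) and take $N=n+1$. The triple $(X,g,0)$ is admissible and has defect zero. Fix an integer $i$. Apply Proposition \ref{prop:excise} with $\eps=1/i$ to each stratum of codimension at least three, in order of decreasing codimension. Then apply Proposition \ref{prop:two}, and round the corners by Lemma \ref{lem:round}. The number of steps does not depend on $i$. We arrange that each step takes place within distance $1/i$ of the singular set and changes the total measure by at most $1/i$. We keep the connected component $W_i$ of a fixed regular point.

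The $W_i$ are smooth compact weighted manifolds with $\dft(W_i)\to0$. Excision only increases the metric, so the maps of Proposition \ref{prop:two} give $(1+o(1))$-Lipschitz maps $W_i\to X$. Hence the $W_i$ exhaust $X^\reg$. By Proposition \ref{prop:absorb}, the space $X$ is a limit of weighted manifolds with strictly convex boundary and $\Ric_{n+2}\ge K-o(1)$. Proposition \ref{prop:close} and a diagonal argument give (iii).
\end{proof}

\section{Consequences for the topology of limit spaces}\label{sec:B}

\subsection{Excision of a submanifold}

A smooth submanifold can be treated as a stratum whose link is a round sphere.

\begin{prop}\label{prop:sub}
Let $(W^n,g,\mu)$ be compact and connected, with smooth strictly convex boundary and $\Ric_N\ge K$ for some $N\ge n+1$. Let $S$ be a compact submanifold of codimension at least three, with $\partial S=S\cap\partial W$, which meets $\partial W$ orthogonally. Let $N'>N$ and $\eps>0$. There are a compact connected domain $W'\subset W\setminus S$ and a weighted structure $(g',\mu')$ on it such that:
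\begin{enumerate}[(i)]
\item $\partial W'$ is smooth and strictly convex, and $\Ric_{N'}\ge K-\eps$;
\item $\dist\le\dist'\le\dist+\eps$ on $W'$, the set $W'$ is $\eps$-dense in $W$, and $|\mu'-\mu|(W)\le\eps$;
\item there is a retraction $W\setminus S\to W'$ that moves points by at most $\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose an auxiliary metric for which $\partial W$ is totally geodesic. Its exponential map, restricted to the $g$-normal bundle of $S$, gives a tube in which $\partial W=\pi_S^{-1}(\partial S)$. Let $r_S$ be the $g$-norm on the normal bundle. Then $(W,g,f)$ is admissible, with $S$ as its only singular stratum, and it has defect zero.

Proposition \ref{prop:excise} and Lemma \ref{lem:round} give domains in $W$ whose defects tend to zero. With the inclusion maps, they exhaust $\Omega=W\setminus(S\cup\partial W)$. Proposition \ref{prop:absorb} gives (i) and (ii), since each operation only increases the metric. For (iii), push radially out of the removed tube, and then off the rounded corners along an inward vector field.
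\end{proof}

\subsection{Proof of Theorem \ref{thB}}

\begin{proof}
We may assume that $\eps$ is small. Fix numbers $\eps_i>0$ with $\sum\eps_i<\eps$, and a dense sequence $(\phi_i)$ in $C(M,\R^{m+1})$. Set $N_i=n+2-2^{-i}$.

\emph{Construction.} We define nested domains $W_i\subset M$ with weighted structures $(g_i,\mu_i)$, with strictly convex boundary and $\Ric_{N_i}\ge K-\eps_1-\dots-\eps_i$. We also define increasing sets $D_i$, each a finite union of smooth $m$-simplices in the interior of $W_i$. Start with $(M,g,\nu_g)$ and an embedded $m$-simplex $D_0$.

Suppose that $W_{i-1}$ and $D_{i-1}$ are given. Approximate $\phi_i$ on $W_{i-1}$ by a smooth map that is constant along the normal geodesics in a thin collar of the boundary, and subtract a small generic vector. By Sard's theorem, we obtain a map $\phi_i'$ which is $\eps_i$-close to $\phi_i$, has $0$ as a regular value, and does not vanish on $D_{i-1}$. Its zero set $S_i$ has codimension $m+1\ge3$ and is orthogonal to the boundary. Apply Proposition \ref{prop:sub} to $S_i$ with $N'=N_i$. Take the error smaller than $\eps_i$, and the removed region so thin that it stays away from $D_{i-1}$. This defines $W_i$. If $S_i$ is empty, we change nothing.

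If $n\le2m$, let $D_i=D_{i-1}$. If $n\ge2m+1$, let $A_i$ be the $m$-skeleton of a fine smooth triangulation of $W_i$, pushed slightly into the interior. Let $A_i'$ be a small generic perturbation of $A_i$, and set $D_i=D_{i-1}\cup A_i\cup A_i'$. Then $A_i\cap A_i'=\emptyset$. Every continuous map from the $m$-ball to $W_i$ is $\eps_i$-close to a map into $A_i$ and to a map into $A_i'$.

\emph{The limit.} Let $X=\bigcap W_i$. On $X$, the distances $\dist_i$ increase and converge uniformly to a distance $\dist$ with $\dist_g\le\dist\le\dist_g+\eps$. It is continuous and dominates $\dist_g$, so it induces the topology of $X$. The measures $\mu_i$ converge in total variation to a measure $\mu$ carried by $X$. Iterating Proposition \ref{prop:sub}(ii) shows that $X$ is $(\sum_{j>i}\eps_j)$-dense in $(W_i,\dist_i)$. Hence $(W_i,\dist_i,\mu_i)$ converges to $(X,\dist,\mu)$, and Proposition \ref{prop:close} gives assertion (i).

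\emph{The dimensions.} The essential dimension is lower semicontinuous under convergence of $\RCD(K-1,n+2)$ spaces \cite{Ki}. Since $W_i\to X$, that of $X$ is at most $n$. Since $X\to M$ as $\eps\to0$, it is at least $n$ when $\eps$ is small.

The covering dimension of $X$ is at least $m$, because $X\supset D_0$. A continuous map $X\to\R^{m+1}$ extends to $M$, so it is a uniform limit of maps $\phi_i'|_X$. These do not vanish. Applying this to translates, we see that no map $X\to\R^{m+1}$ has a stable value. By \cite[Theorem VI.2]{HW}, the covering dimension is at most $m$. This proves (ii).

\emph{The Menger compactum.} We use Bestvina's theorem \cite{Be}. A compact metric space of dimension $m$ is homeomorphic to the $m$-dimensional universal Menger compactum if it is $(m-1)$-connected and locally $(m-1)$-connected, and if any two maps of the $m$-ball into it can be approximated by maps with disjoint images. The last property holds because $A_i\cup A_i'\subset X$ for all $i$.

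Let $j\le m$, and let $u$ be a map from the $j$-ball to $W_i$ that sends the boundary into $X$. By general position, an arbitrarily small perturbation fixing the boundary makes $u$ avoid $S_{i+1}$. Compose it with the retraction to $W_{i+1}$, and repeat. In the limit we get a map into $X$ with the same boundary values, at $\dist_g$-distance at most $2\sum_{l>i}\eps_l$ from $u$. Taking $i=0$ shows that $X$ is $(m-1)$-connected when $M$ is. Taking $i$ large and using the local contractibility of $W_i$ shows that $X$ is locally $(m-1)$-connected. This proves (iii).
\end{proof}

\subsection{Proof of Corollary \ref{corC}}

\begin{proof}
The round sphere gives the case $m=n$. Theorem \ref{thB}, applied to the round sphere, gives the cases $2\le m<n$ and the last assertion.

Conversely, let $X$ be a compact $\RCD(K,N)$ space of covering dimension at most one. Maps from closed subsets of $X$ to a circle extend to $X$ \cite[Theorem VI.4]{HW}. So every simple closed curve is a retract of $X$, and is not contractible in $X$. Since $X$ is semi-locally simply connected \cite{Wa}, small balls contain no simple closed curve. They are therefore real trees, and so are the tangent cones. Hence the essential dimension of $X$ is at most one.
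\end{proof}

\end{document}
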